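\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\search}{\textsc{CappedSearch}}
\newcommand{\staged}{\textsc{StagedMatch}}

\begin{document}
\title{Online Metric Matching with Recourse:\\ From Logarithms to Iterated Logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Online Metric Matching with Recourse, $k$ servers lie in a metric space and clients arrive one at a time. An algorithm must keep the clients matched to distinct servers at low total distance while re-matching few of them. For general metrics, the best known algorithm, due to Gupta, Krishnaswamy and Sandeep, is $O(\log k)$-competitive with $O(\log k)$ recourse. A constant ratio with small recourse is known on the line, where the best amortized recourse is $O(\sqrt{\log k})$.

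We give, for every $h\ge1$, a deterministic $O(h)$-competitive algorithm for general metrics with $O(h+\log^{(h)}k)$-amortized recourse, where $\log^{(h)}$ is the $h$-fold iterated logarithm. Thus a constant ratio is possible with recourse below any fixed iterated logarithm, and both quantities can be made $O(\log^*k)$ at once. We also show that they cannot both be constant. Even for randomized algorithms, one of them must be $\Omega(\alpha(k))$, where $\alpha$ is the inverse Ackermann function.
\end{abstract}

\section{Introduction}

Online Metric Matching asks us to assign arriving clients to distinct servers so that the total distance stays close to the offline optimum. If assignments are final, the best deterministic competitive ratio for $k$ servers is $2k-1$~\cite{KP93,KMV94}. The best randomized ratio lies between $\Omega(\log k)$ and $O(\log^2k)$~\cite{MNP06,BBGN14}. Gupta, Krishnaswamy and Sandeep~\cite{GKS20}, and independently Megow and N\"olke~\cite{MN20}, studied what can be gained by revising a few assignments.

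\begin{problem}[Online Metric Matching with Recourse]
A multiset $S$ of $k$ servers in a metric space with distance $d$ is known in advance. Clients $c_1,c_2,\dots$, at most $k$ in all, are revealed one by one. After each arrival the algorithm outputs a matching of all clients seen so far to distinct servers. Its cost is the sum of the matched distances. Giving an earlier client a different server costs one unit of \emph{recourse}.
\end{problem}

\begin{definition}
Let $\OPT_t$ be the least cost of matching $c_1,\dots,c_t$. An algorithm is \emph{$\rho$-competitive with $\beta$-amortized recourse} if, for every $t$, its matching at time $t$ costs at most $\rho\,\OPT_t$ and its total recourse up to time $t$ is at most $\beta t$. For a randomized algorithm both bounds are on expectations, with the input fixed in advance.
\end{definition}

The main result of~\cite{GKS20} for general metrics is a deterministic algorithm with $\rho=O(\log k)$ and $\beta=O(\log k)$. Our first result improves both bounds. Write $\log x=\max\{1,\log_2x\}$, let $\log^{(h)}$ be its $h$-fold iterate, and let $\log^*k$ be the least $h\ge1$ with $\log^{(h)}k=1$.

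\begin{theorem}\label{thm:upper}
For every integer $h\ge1$ there is a deterministic algorithm for general metrics that is $O(h)$-competitive with $O(h+\log^{(h)}k)$-amortized recourse. The hidden constants are absolute, and the running time is polynomial in $k$ and $h$.
\end{theorem}

\begin{corollary}
For every fixed $h$ there is an $O(1)$-competitive algorithm with $O(\log^{(h)}k)$-amortized recourse. There is also an $O(\log^*k)$-competitive algorithm with $O(\log^*k)$-amortized recourse.
\end{corollary}

To our knowledge, no constant-competitive algorithm with polylogarithmic recourse was known for general metrics. The recourse bound is new even on the line, where the best previous bound at a constant ratio is Harada's $O(\sqrt{\log k})$~\cite{Har26}. His ratio is $3+\varepsilon$, whereas our constants are large.

The algorithm of~\cite{GKS20} bounds the recourse of every single client, and ours does not. This is unavoidable. The proof of the lower bound in~\cite{GKS20} shows that a deterministic algorithm which re-matches each client at most $C$ times has ratio $\Omega(\log k/\log(C+2))$.

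Our algorithm maintains virtual matchings together with dual prices, and its output follows them only in part. The proof has three steps. First, the output needs to be rebuilt from a virtual matching only when prices have doubled along a good share of the optimal solution, and this happens rarely. Second, a client with many servers to choose from is attached to a whole group of them, so losing its server costs a single re-match. These two ideas match all but a $1/\Delta$ fraction of the clients at a cost of $\mathrm{polylog}\,\Delta$ re-matches per client. Third, the remaining clients can be passed to a smaller instance at an \emph{additive} loss in ratio and recourse. That instance can afford an exponentially larger $\Delta$, and so on.

It is natural to ask whether the ratio and the recourse can both be constant. Our second result shows that they cannot. Let $A_1(x)=2^x$, let $A_{j+1}(x)$ be the result of applying $A_j$ to $x$ exactly $x$ times, and let $\alpha(k)=\min\{j:A_j(j)\ge k\}$.

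\begin{theorem}\label{thm:lower}
Let $\rho,\beta$ be positive integers. No algorithm, deterministic or randomized, is $\rho$-competitive with $\beta$-amortized recourse on all instances with at most $A_{16\rho+3}(100(\rho+\beta))$ servers. Hence on instances with at most $k$ servers, every algorithm has $\max\{\rho,\beta\}=\Omega(\alpha(k))$.
\end{theorem}

The best possible value of $\max\{\rho,\beta\}$ therefore lies between $\Omega(\alpha(k))$ and $O(\log^*k)$. We do not close this gap.

\subsection{Related Work}

On the line, a constant ratio with $O(\log k)$-amortized recourse was obtained in~\cite{GKS20,MN20}, and the first of these papers conjectures that constant recourse suffices there. Harada~\cite{Har26} reduced the recourse to $O(\sqrt{\log k})$. He also reports a recent $(1+\varepsilon)$-competitive algorithm for the line with $O(\varepsilon^{-4}\log k)$-amortized recourse. Without recourse, the ratio on the line is $O(\log k)$~\cite{Rag18} and $\Omega(\sqrt{\log k})$~\cite{PS21}. Recourse has also been studied for maximum bipartite matching~\cite{BHR19} and for Steiner trees~\cite{GGK16}. For Steiner trees, in contrast to Theorem~\ref{thm:lower}, constant recourse does give a constant ratio.

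We use several known ideas. The search in Section~\ref{sec:search} is Raghvendra's net-cost augmentation~\cite{Rag16} with a cap on the prices, and Lemma~\ref{lem:length} follows his bound on path lengths. Recomputing batches of geometrically decreasing size is the method of~\cite{GKS20}, and goes back to Bentley and Saxe~\cite{BS80}. On the line, \cite{MN20,Har26} update their output from Raghvendra's virtual matching when a search interval grows, and \cite{MN20} complete a frozen matching along alternating paths. Our server groups resemble the density nets of~\cite{CDG06}. The lower bound uses increasingly sparse rounds of random clients, as in~\cite{PS21}, and a counting argument in the style of the range-query lower bounds of~\cite{Yao82,AS87}.

\subsection{Outline}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:search} describes the search on which everything is built. We prove Theorem~\ref{thm:upper} in Section~\ref{sec:general} and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

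\section{Preliminaries}\label{sec:prelim}

Clients and servers are distinct objects even when they share a location. The cost of a map $V$ between such objects is $\sum_x d(x,V(x))$. We write $\Ball(x,r)$ for the closed ball of radius $r$ around $x$. A step \emph{changes} a client if its server before the step differs from its server after it. Becoming matched or unmatched counts as a change, so the number of changes bounds the recourse.

Our intermediate instances allow deletions. All servers are known at the start, and in each step either one client arrives or one server is deleted. A deleted server may no longer be used. Such an instance is \emph{$(n,W)$-bounded} if it has at most $n$ steps and some matching $M^*$, of cost at most $W$, matches all its clients to servers that are never deleted. Until the last part of Section~\ref{sec:proof}, our algorithms know $n$ and $W$. The matching $M^*$ is used only in the analysis.

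\begin{lemma}\label{lem:exit}
Let $P\subseteq X$ be finite sets, and let $V:X\to S$ and $U:X\setminus P\to S$ be injections. From $c\in P$, apply $V$ and $U^{-1}$ alternately until a server outside the image of $U$ is reached, and call this server the \emph{exit} of $c$. The paths traced from different elements of $P$ are disjoint. Matching each $c\in P$ to its exit costs at most $\cost(U)+\cost(V)$.
\end{lemma}
\begin{proof}
The edges of $U$ and $V$ form a bipartite graph of maximum degree two between $X$ and $S$, in which the elements of $P$ have degree one. The paths are components of this graph. The cost bound is the triangle inequality.
\end{proof}

We also need the basic property of the \textsc{Permutation} algorithm.

\begin{lemma}[\cite{KP93,KMV94}; see {\cite[Section 3]{GKS20}}]\label{lem:perm}
One can compute online, in polynomial time, nested sets $\emptyset=S_0^*\subset S_1^*\subset\cdots$ such that $S_t^*$ is the server set of an optimal matching of $c_1,\dots,c_t$. For $a<b$, the clients $c_{a+1},\dots,c_b$ can be matched onto $S_b^*\setminus S_a^*$ at cost at most $2\,\OPT_b$.
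\end{lemma}

\section{The \search{} algorithm}\label{sec:search}

A \emph{state} consists of a set of clients, a set of \emph{present} servers, a partial matching $M$ between them, and \emph{prices} $\varphi\ge0$ on them such that
\begin{itemize}
\item[(P1)] $\varphi(c)\le\varphi(s)+3d(c,s)$ for every client $c$ and present server $s$;
\item[(P2)] $\varphi(c)=\varphi(s)+d(c,s)$ for every $(c,s)\in M$;
\item[(P3)] $\varphi(s)=0$ for every unmatched server $s$.
\end{itemize}
A pair is \emph{tight} if (P1) holds with equality. Some unmatched servers may be declared \emph{abundant}, and they are never matched while they remain so. The initial state has no clients and all prices zero.

There are three \emph{operations}. We may add a client with price zero. We may remove a server, which leaves its partner unmatched if it has one. Finally, we may run Algorithm~\ref{alg:search} from an unmatched client $c$ with a \emph{cap} $\theta\ge0$.

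\begin{algorithm}
\caption{\search$(c,\theta)$}\label{alg:search}
\begin{algorithmic}[1]
\State start a tree that consists of the root $c$
\While{all clients in the tree have price below $\theta$ and the tree has no unmatched server}
\If{there is a tight pair $(c',s)$ with $c'$ in the tree and $s$ outside it}
\State attach $s$ to $c'$; if $s$ is matched, attach its partner to $s$
\Else
\State raise all prices in the tree equally, until such a pair appears or a client's price reaches $\theta$
\EndIf
\EndWhile
\State let $z$ be the unmatched server in the tree, or, if there is none, a client in it of price at least $\theta$
\State if $z$ is an abundant server, replace $z$ by its parent, and call this client \emph{pooled}
\State flip $M$ along the tree path $Q$ from $c$ to $z$\label{line:flip}
\State for each pair $(c',s)$ that has just entered $M$, raise $\varphi(s)$ by $2d(c',s)$
\end{algorithmic}
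\end{algorithm}

All operations preserve (P1)--(P3), and \emph{no operation lowers a price}. We call $z$ the \emph{end} of the search. It is of one of three kinds:
\begin{itemize}
\item a server that has just become matched;
\item an unmatched client with $\varphi(z)\ge\theta$;
\item an unmatched pooled client, with $\varphi(z)<\theta$ and an abundant server at distance $\varphi(z)/3$.
\end{itemize}
If $z\ne c$, then $c$ is now matched. No vertex other than $c$ and $z$ changes between matched and unmatched.

The \emph{length} of a search is the length of $Q$, which is at least $d(c,z)$. The length of the removal of a matched server is the distance to its partner. All other operations have length zero.

\begin{lemma}\label{lem:length}
The total length of a sequence of operations is at most the sum of the caps of its searches plus $2\cost(M_0)$, where $M_0$ is the matching at the start of the sequence.
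\end{lemma}
\begin{proof}
Suppose a search adds pairs of total length $f$ and drops pairs of total length $b$. If $Q$ has an edge, then $\varphi(c)\le\theta$. Just before line~\ref{line:flip}, summing the tight equalities and (P2) along $Q$ gives $3f-b=\varphi(c)-\varphi(z)\le\theta$. Hence, whether or not $Q$ has an edge,
\[f+b=(3f-b)-2(f-b)\le\theta-2(f-b),\]
and $f-b$ is the change in $\cost(M)$. The length of a removal is also at most $-2$ times the change in $\cost(M)$. Summing proves the lemma, because the final cost is nonnegative.
\end{proof}

\begin{lemma}\label{lem:count}
Consider a state whose clients belong to an $(n,W)$-bounded instance and in which all servers used by $M^*$ are present. Then
\[\cost(M)+\sum_{c\text{ unmatched}}\varphi(c)\le3W.\]
Moreover, for every $\theta\ge0$, the number of unmatched clients of price above $\theta$ is at most the number of clients $c$ with $\varphi(M^*(c))\le\theta<\varphi(c)$.
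\end{lemma}
\begin{proof}
By (P2) and (P3), the left side equals $\sum_c\varphi(c)-\sum_s\varphi(s)$. This is at most $\sum_c(\varphi(c)-\varphi(M^*(c)))$, which is at most $3W$ by (P1).

Every server of price above $\theta$ is matched, and its partner has price above $\theta$. So the matched clients of price above $\theta$ are at least as many as the clients $c$ for which both $c$ and $M^*(c)$ have price above $\theta$. Subtract both counts from the number of clients of price above $\theta$.
\end{proof}

\medskip\noindent{\bf Guides.}
Fix an $(n,n)$-bounded instance without deletions, and let $\Delta\ge0$. The \emph{$\Delta$-guide} is a state with no abundant servers. In step $t$ it adds $c_t$ and runs \search$(c_t,\Delta)$. Let $z_t$ be the end of this search.

An unmatched client never joins a later tree. So the $z_t$ are distinct, and $Z_t=\{z_1,\dots,z_t\}$ consists of the guide's matched servers and unmatched clients. The \emph{residual instance} $I_\Delta$ has the original servers. In step $t$, the vertex $z_t$ arrives if it is a client and is deleted if it is a server. Note that $I_0$ is the original instance.

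\begin{lemma}\label{lem:guide}
\begin{itemize}
\item[(a)] $I_\Delta$ is $(n,4n)$-bounded. If $\Delta>0$, it has at most $3n/\Delta$ clients.
\item[(b)] There is a bijection from $\{c_1,\dots,c_t\}$ to $Z_t$ of cost at most $3n$.
\item[(c)] The sum of $d(c_t,z_t)$ over any $L$ consecutive steps is at most $L\Delta+6n$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:count}, the guide's matching always costs at most $3n$, and the prices of its unmatched clients sum to at most $3n$. Each of these prices is at least $\Delta$, which gives the count in (a). For boundedness, apply Lemma~\ref{lem:exit} with $V=M^*$ and with $U$ the guide's final matching. For (b), send matched clients to their partners and unmatched clients to themselves. Part (c) follows from Lemma~\ref{lem:length}.
\end{proof}

\section{Online matching with recourse for general metrics}\label{sec:general}

We first show how to match all but a few clients (Section~\ref{sec:staged}). We then show how to pass the rest to a residual instance with fewer clients (Section~\ref{sec:complete}), and iterate (Section~\ref{sec:proof}).

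\subsection{Algorithm \staged{} for Most Clients}\label{sec:staged}

\begin{proposition}\label{prop:staged}
Let $\Delta\ge2$. There is a deterministic online algorithm that, on any $(n,4n)$-bounded instance with $m$ clients, maintains a partial matching to undeleted servers such that
\begin{itemize}
\item its cost is always $O(n)$;
\item it always leaves $O(n/\Delta)$ clients unmatched;
\item the total number of changes is $O(n+m\log^{17}\Delta)$.
\end{itemize}
\end{proposition}

The key feature is that the polylogarithmic factor multiplies $m$ and not the number of deletions. We may assume $m\ge1$. Set
\[W=4n,\quad J=\lceil\log\Delta\rceil,\quad \ell=J+1,\quad \lambda=\ell^2,\quad q=2\ell^6,\quad L_j=\frac{n}{2^j\ell^3}\quad(0\le j\le J).\]

\medskip\noindent{\bf Groups.}
At the start we form disjoint \emph{groups} of $q$ servers. While at least $q$ servers are ungrouped, take a smallest ball that is centered at an ungrouped server and contains $q$ ungrouped servers, and make those $q$ servers a group.

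\begin{lemma}\label{lem:groups}
For every point $x$ and every $r>0$, all but at most $q-1$ of the servers in $\Ball(x,r)$ belong to groups contained in $\Ball(x,5r)$.
\end{lemma}
\begin{proof}
As long as $q$ servers of $\Ball(x,r)$ are ungrouped, the chosen ball has radius at most $2r$. The new group then has diameter at most $4r$, so it lies in $\Ball(x,5r)$ if it meets $\Ball(x,r)$.
\end{proof}

Groups are initially \emph{open}. A group is \emph{closed}, permanently, as soon as fewer than $\lambda$ of its members are undeleted. It may also be closed in part 3 of a stage below.

\medskip\noindent{\bf Events.}
All members of open groups, deleted or not, are present and abundant in our states. Every pooled client is attached to a group, and all other unmatched clients are called \emph{pending}. There are three kinds of \emph{events}, which are applied to a state as follows.
\begin{itemize}
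\item \emph{A client arrives.} Add it as a pending client.
\item \emph{A group is closed.} Remove the members that had been deleted by the time of closing. The other members stop being abundant, and the clients attached to the group become pending.
\item \emph{A server that is not in an open group is deleted.} Remove it.
\end{itemize}
A deletion inside an open group is not itself an event. A server that is never deleted is never removed, so Lemma~\ref{lem:count} applies to all our states.

\medskip\noindent{\bf Proxies.}
A search may change many pairs of $M$. Each state therefore also carries a \emph{proxy}, which is another perfect matching between the clients and the servers covered by $M$. It is updated as follows.
\begin{itemize}
\item If a search from $c$ ends at a server $z$, add the pair $(c,z)$.
\item If it ends at a client $z\ne c$, give the proxy partner of $z$ to $c$.
\item If a server $s$ with $(c',s)\in M$ is removed, delete the proxy pairs containing $s$ or $c'$. If these are two different pairs $(c'',s)$ and $(c',s')$, add $(c'',s')$.
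\end{itemize}
Each operation thus affects at most two clients of the proxy. By the triangle inequality, it raises the cost of the proxy by at most its own length.

\medskip\noindent{\bf Stages.}
We store a \emph{base} state $\sigma_{-1}$, at first the initial state, and states $\sigma_0,\dots,\sigma_J$. \emph{Stage $j$} computes $\sigma_j$ from a copy of $\sigma_{j-1}$ in three parts.
\begin{enumerate}
\item Apply, in order, all events so far that $\sigma_{j-1}$ has not seen.
\item Run \search$(c,2^j)$ once for each client $c$ that is pending after part 1.
\item For each client $z$ pooled in part 2, let $r(z)$ be the least number in $\{1,2,4,\dots,2^J\}$ that is at least $\varphi(z)/3$. Attach these clients to \emph{distinct} open groups, so that the group of $z$ is contained in $\Ball(z,5r(z))$.

If this is impossible, Hall's theorem gives a set $H$ of these clients with fewer than $|H|$ eligible groups in total. Then close every open group that meets $\Ball(z,r(z))$ for some $z\in H$, and discard this attempt at stage $j$.
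\end{enumerate}

Stage $j$ is \emph{stale} if $\sigma_j$ was not computed from the present $\sigma_{j-1}$, or if more than $L_j$ events have occurred since it was computed. The \emph{current state} $\sigma$ is $\sigma_J$ with all later events applied. Algorithm~\ref{alg:staged} is run once at the start and once after every step.

\begin{algorithm}
\caption{\staged}\label{alg:staged}
\begin{algorithmic}[1]
\Loop
\If{some stage is stale}
\State attempt to compute the first stale stage
\ElsIf{the proxy of $\sigma$ costs more than $70W$}
\State \emph{commit}: make $\sigma$ the new base, and reset the proxy of the base to its matching $M$
\Else
\State output the proxy of $\sigma$, with each pooled client seated at a server of its group, and stop
\EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

A pooled client keeps its seat while it stays attached to the same group and the seat is undeleted. Otherwise it takes any unoccupied, undeleted member of its group. Lemma~\ref{lem:commit} below shows that such a member exists. The next two lemmas bound the numbers of discarded attempts and of commits, so the loop terminates.

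\begin{lemma}\label{lem:events}
At most $m\ell$ attempts are discarded, and the total number of events is $E=O(n/\ell^4+m\ell^{13})$.
\end{lemma}
\begin{proof}
A client $z$ pooled in part 2 has a member of an open group within distance $r(z)$. After a discarded attempt with $z\in H$, no open group ever again meets $\Ball(z,r(z))$. So each pair $(z,r(z))$ occurs in at most one discarded attempt, and the sizes of all the sets $H$ sum to at most $m\ell$.

By Lemma~\ref{lem:groups}, a discarded attempt closes at most $|H|+(q-1)|H|=q|H|$ groups. Each of them accounts for at most $q+1$ events, namely its closing and the later deletions of its members. This gives at most $q(q+1)m\ell$ events.

Any other closed group has had at least $q/2$ members deleted, so there are at most $2n/q$ such groups. Each accounts for at most $\lambda$ events, for a total of at most $n/\ell^4$. Finally, there are $m$ arrivals and fewer than $q$ deletions of ungrouped servers.
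\end{proof}

Let $p_j$ be the number of pending clients in $\sigma_j$. They all have price at least $2^j$, so Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:pending}
p_j\le3W/2^j.
\end{equation}

\begin{lemma}\label{lem:commit}
There are fewer than $J$ commits. In every state, at most $\lambda$ clients are attached to any one group.
\end{lemma}
\begin{proof}
Consider any moment at which at most $J$ commits have been made. Every state then descends from the initial state through at most $(J+1)\ell=\lambda$ stages. A stage attaches at most one client to a group, so the second claim holds. In particular, an event makes at most $\lambda$ clients pending.

For a client $c$ of the instance, let $d_c=d(c,M^*(c))$. Define its \emph{level} in a state as $\log_2$ of its price after the price is clipped to the interval $[1,2^J]$. A client that has not yet been added has level $0$. Let
\[\Psi=\sum_c d_c\cdot\mathrm{level}(c),\qquad\text{so that } 0\le\Psi\le JW.\]
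We show that the next commit raises the value of $\Psi$ in the base by more than $W$. The $J$-th commit therefore cannot occur, and both claims follow.

At a commit no stage is stale, so $\sigma_{-1},\sigma_0,\dots,\sigma_J,\sigma$ lie along one sequence of operations. Let $\delta_c\ge0$ be the increase in the level of $c$ from $\sigma_{-1}$ to $\sigma$, and let $\delta=\sum_cd_c\delta_c$ be the increase in $\Psi$.

Stage $0$ runs at most $n$ searches. Stage $j\ge1$ was computed at a time when stage $j-1$ was not stale. So it applies at most $L_{j-1}$ events and runs at most $p_{j-1}+\lambda L_{j-1}$ searches. The caps of all the searches therefore sum to at most
\begin{equation}\label{eq:caps}
n+\sum_{j=1}^J2^j(p_{j-1}+\lambda L_{j-1})\le3n+4\sum_{j=0}^J2^{j-1}p_j.
\end{equation}

Let $\varphi_j$ denote the prices in $\sigma_j$. Integrating the second part of Lemma~\ref{lem:count} over $\theta\in[2^{j-1},2^j)$ gives $2^{j-1}p_j\le\sum_cw_j(c)$. Here $w_j(c)$ is the length of
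\[[\varphi_j(M^*(c)),\varphi_j(c))\cap[2^{j-1},2^j),\]
or $0$ if $c$ is not in $\sigma_j$. By (P1), $w_j(c)\le3d_c$.

Fix $c$. The indices $j$ with $2^j\le3d_c$ contribute at most $3d_c$ to $\sum_jw_j(c)$, since $w_j(c)\le2^{j-1}$. If $2^j>3d_c$ and $w_j(c)>0$, then $2^{j-1}<\varphi_j(c)<2^{j+1}$. Let $j_1$ and $j_2$ be the first and last indices of this second kind, if there are any. Prices do not decrease, so the level of $c$ is at most $j_1+1$ in the base and at least $j_2-1$ in $\sigma$. Hence there are at most $\delta_c+3$ such indices. Altogether,
\[\sum_{j=0}^J2^{j-1}p_j\le\sum_c3d_c(4+\delta_c)\le12W+3\delta.\]

The proxy of the base equals its matching, which costs at most $3W$. By Lemma~\ref{lem:length} and~\eqref{eq:caps}, the proxy of $\sigma$ costs at most
\[3W+\bigl(3n+48W+12\delta+6W\bigr)\le58W+12\delta.\]
It costs more than $70W$, so $\delta>W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:staged}]
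The state $\sigma$ has seen all events. So its proxy uses only undeleted servers outside open groups, and its pooled clients are attached to open groups. An open group has at least $\lambda$ undeleted members, so by Lemma~\ref{lem:commit} all pooled clients can be seated.

\emph{Cost.} The proxy costs at most $70W$. The price of a client $z$ does not change while it is pooled, and its seat is within distance $5r(z)\le5+\frac{10}{3}\varphi(z)$. By Lemma~\ref{lem:count}, the seats cost at most $5n+10W$ in total.

\emph{Unmatched clients.} These are the pending clients of $\sigma$. There are at most $p_J+\lambda L_J=O(n/\Delta)$ of them.

\emph{Changes.} Call a client's proxy partner or group, if it has one, its \emph{assignment}. A search alters at most two assignments, and an event alters at most $\lambda$. By~\eqref{eq:pending}, at the end of any step and for any $j\ge1$, the number of assignments in which $\sigma$ and $\sigma_{j-1}$ differ is
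\[O\Bigl(\sum_{i=j}^J(p_{i-1}+\lambda L_{i-1})+\lambda L_J\Bigr)=O(n/2^j).\]
We now divide the steps into three kinds.
\begin{itemize}
\item Steps with a commit alter at most $Jm$ assignments of $\sigma$ in total.
\item Steps with no commit and no recomputed stage alter at most $\lambda E$ in total.
\item In any other step, let $j$ be the smallest recomputed stage. Then $\sigma_{j-1}$ is unchanged, so the step alters $O(n/2^j)$ assignments. For $j=0$ this holds because $m\le n$. Stage $j$ was stale because more than $L_j$ events had occurred since it was last computed. So there are at most $E/L_j$ such steps for each $j$, and together they alter $O(E\ell^3)$ assignments for each $j$.
\end{itemize}
The total is $O(Jm+E\ell^4)=O(n+m\ell^{17})$ by Lemma~\ref{lem:events}. The only other changes in the output come from deleted seats, and there are at most $n$ of these.
\end{proof}

\subsection{Completing the Matching}\label{sec:complete}

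Fix an $(n,n)$-bounded instance without deletions. By \emph{solving} $I_\Delta$ we mean maintaining, online, a matching of all its arrived clients to undeleted servers.

\begin{lemma}\label{lem:compose}
Let $0\le\Delta\le\Delta'$ and $2\le\Delta'\le4n$, and let $m$ be the number of clients of $I_\Delta$. Suppose $I_{\Delta'}$ can be solved with cost at most $K$ at all times and with $N$ changes in total. Then $I_\Delta$ can be solved with cost at most $K+O(n)$ and with $N+O(n+m\log^{17}\Delta')$ changes. The hidden constants are absolute.
\end{lemma}

The servers used by \staged{} may be quite different from those used by either guide. The proof reconciles them along alternating paths, which we follow only from the few unmatched clients.

\begin{proof}
Write $z_t,Z_t$ for the $\Delta$-guide and $z'_t,Z'_t$ for the $\Delta'$-guide. Let $T'$ be the given solution of $I_{\Delta'}$. We simulate \staged{} on $I_\Delta$ with parameter $\Delta'$, which Lemma~\ref{lem:guide}(a) allows. Put $L=\lceil n/\Delta'\rceil$, so that $L\Delta'\le5n$.

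We keep a partial matching $B$ and a bijection $Y:Z_t\to Z'_t$, both initially empty. In a step $t$ divisible by $L$ we \emph{refresh} them: $B$ becomes the present output of \staged, and $Y$ becomes a bijection of least cost. In any other step we leave $B$ alone and extend $Y$ by $z_t\mapsto z'_t$. By Lemma~\ref{lem:guide}(b) and (c), at all times
\[\cost(Y)\le6n+2(L\Delta'+6n)=O(n).\]

Define $V:Z_t\to S$ by $V(x)=Y(x)$ if $Y(x)$ is a server, and $V(x)=T'(Y(x))$ otherwise. Since $T'$ avoids the servers in $Z'_t$, the map $V$ is injective. Its cost is at most $\cost(Y)+K$.

Define a second injection $U$ as follows. Put $U(s)=s$ for every server $s\in Z_t$. Put $U(c)=B(c)$ for every client that $B$ matches to a server outside $Z_t$. Let $P$ be the set of the remaining clients in $Z_t$. Each step adds at most one client to $P$ between refreshes, so $|P|\le O(n/\Delta')+L=O(L)$.

Our solution matches each client outside $P$ to $B(c)$, and each client in $P$ to its exit from Lemma~\ref{lem:exit}. The exits are distinct and lie outside the image of $U$. So they are undeleted and not otherwise used. The cost is at most
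\[\cost(B)+\cost(U)+\cost(V)\le K+O(n).\]

Consider a step without a refresh. Clients outside $P$ keep their servers, and at most one client joins $P$. The path of an old member of $P$ stays the same unless it reaches the server $z_t$, or it contains some $x$ for which $T'$ has just changed the client $Y(x)$. The paths are disjoint. So our solution has at most two more changes in this step than $T'$ has.

In a step with a refresh, a client changes only if it is in $P$ before or after the step, or if the old and new $B$ differ on it. There are at most $n/L$ refreshes, so the first case accounts for $O(n)$ changes. The second accounts for at most the total number of changes of \staged, which Proposition~\ref{prop:staged} bounds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:proof}

\noindent{\bf Known bounds.}
Suppose first that the instance is $(n,W)$-bounded for known $n$ and $W>0$. Scale the distances so that $W=n$. Define
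\[\Delta_h=4n,\qquad \Delta_i=\min\{\Delta_{i+1},\ \log^{17}\Delta_{i+1}\}\quad(1\le i<h),\qquad \Delta_0=0.\]
Then $\Delta_i\ge4$ for $i\ge1$. By Lemma~\ref{lem:guide}(a), the instance $I_{\Delta_h}$ has no clients, so the empty matching solves it. Apply Lemma~\ref{lem:compose} to $(\Delta_i,\Delta_{i+1})$ for $i=h-1,\dots,0$. Each application adds $O(n)$ to the cost.

For $i\ge1$, the instance $I_{\Delta_i}$ has at most $3n/\Delta_i$ clients, and $\log^{17}\Delta_{i+1}=O(\Delta_i)$. So this application adds $O(n)$ changes. The application with $i=0$ adds $O(n\log^{17}\Delta_1)$ changes.

We claim that $\log\Delta_{h-i}\le200\log^{(i+1)}n$ for $0\le i<h$. This is clear for $i=0$. The inductive step follows from $17\log(200y)\le200\log y$, which holds for $y\ge1$. Thus we solve $I_0$ with cost $O(hW)$ and with $O(n(h+(\log^{(h)}n)^{17}))$ changes. Running this construction with $h+1$ in place of $h$ gives cost $O(hW)$ and $O(n(h+\log^{(h)}n))$ changes.

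\medskip\noindent{\bf Unknown bounds.}
While $\OPT_t=0$, match $c_t$ to the server in $S_t^*\setminus S_{t-1}^*$ from Lemma~\ref{lem:perm}, at no cost. Divide the remaining time into \emph{phases}. A phase that begins at time $a+1$ lasts as long as $\OPT_t\le2\,\OPT_{a+1}$.

During the phase, the earlier clients occupy exactly $S_a^*$. The clients of the phase and the servers outside $S_a^*$ form a separate instance. By Lemma~\ref{lem:perm}, its optimum is at most $W=4\,\OPT_{a+1}$. We run the algorithm above on this instance, with $n$ the least power of two that is at least the number of clients seen in the phase. When $n$ doubles, we simulate the phase again from its start with the new value. Switching to the new output takes at most $n$ changes.

Suppose the arrival of $c_{b+1}$ ends the phase. We then re-match $c_{a+1},\dots,c_b$ onto $S_b^*\setminus S_a^*$ at cost at most $2\,\OPT_b\le4\,\OPT_{a+1}$, and we never move these clients again.

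The optimum at the start of a phase more than doubles from one phase to the next. So at time $t$ the completed phases cost at most $4\,\OPT_t$ in total, and the current phase costs $O(h\,\OPT_t)$. Summing over the values of $n$, a phase that has seen $t'$ clients has made $O(t'(h+\log^{(h)}k))$ changes. Summing over phases gives the recourse bound.

The algorithm performs polynomially many searches and matching computations, so it runs in polynomial time.\qed

\section{Lower bounds}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. In the maximum norm, one pair can make progress in all coordinates at once. Each round of our instance demands progress in new coordinates, in random directions. The optimum meets all the demands with the same short pairs. The algorithm must either replace its short pairs or pay for additional long ones.

\medskip\noindent{\bf The instance.}
Let $K=20\rho$ and $N_p=(20K^2)^p$. The number $R$ of rounds is fixed later. The space is $\mathbb{R}^{RK^2}$ with the maximum norm, and its coordinates are indexed by $(p,i)$ with $1\le p\le R$ and $1\le i\le K^2$. Let $\Lambda_p$ be the set of $N_p$ points at unit spacing from $-(N_p-1)/2$ to $(N_p-1)/2$. Put
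\[\Omega=\prod_{(p,i)}\bigl(\Lambda_p\times\{1,\dots,N_p\}\bigr),\qquad k=|\Omega|.\]
Choose independent uniform signs $\epsilon_{p,i}$. Each $\omega=(x_{p,i},a_{p,i})_{p,i}\in\Omega$ gives one server and one client. The server is at the point $x$. The client has coordinate $(p,i)$ equal to $\epsilon_{p,i}(N_p-1)/2$ if $a_{p,i}=1$, and equal to $x_{p,i}$ otherwise.

The \emph{round} of the client is the largest $p$ such that $a_{p,i}=1$ for some $i$, or $0$ if there is no such $p$. Clients arrive round by round, in a fixed order within each round. The input before round $p$ is independent of the signs $\epsilon_{p,i}$.

\begin{lemma}
For every choice of signs, the optimum is at most $k$ at all times.
\end{lemma}
\begin{proof}
Consider a single factor $\Lambda_p\times\{1,\dots,N\}$ with $N=N_p$, and assume by symmetry that its sign is negative. The $j$ leftmost positions hold $jN$ servers and $jN+(N-j)$ clients. So matching in sorted order moves every client by at most $1$. The product of these bijections matches all $k$ clients, each at distance at most $1$ in the maximum norm.
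\end{proof}

Suppose that some algorithm is $\rho$-competitive with $\beta$-amortized recourse on these instances. Let $M_t$ be its matching at the end of round $t$, so that $\mathbb{E}\,\cost(M_t)\le\rho k$. A pair is \emph{born} whenever it enters the algorithm's matching. The birth of a pair of $M_t$ means its latest birth up to then. Let $b(p,t)$ be the expected number of births in rounds $p,\dots,t$. Then $b(0,R)\le(\beta+1)k$.

\begin{lemma}\label{lem:demand}
Let $1\le p\le t\le R$. The pairs of $M_t$ that were born in round $p$ or later and have length at most $KN_p$ have expected total length at least $k/4$.
\end{lemma}
\begin{proof}
Let $g(x)=K^{-2}\sum_i\epsilon_{p,i}x_{p,i}$, and call $g(c)-g(s)$ the \emph{gain} of a pair $(c,s)$. Its absolute value is at most $\min\{d(c,s),N_p\}$.

The sum of $g$ over all servers is $0$, and its sum over all clients is $k(N_p-1)/(2N_p)\ge0.49k$. The number of clients that arrive after round $t$ is at most
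\[kK^2\sum_{p'>t}\frac1{N_{p'}}\le\frac{k}{19N_p}.\]
Pairing these clients arbitrarily with the servers that $M_t$ leaves free gains at most $k/19$. So the total gain of $M_t$ is at least $0.43k$.

A pair longer than $KN_p$ gains at most a $1/K$ fraction of its length. Such pairs therefore gain at most $\rho k/K=k/20$ in expectation.

A pair of $M_t$ born before round $p$ belongs to $M_{p-1}$. This matching and the locations of its clients are independent of the signs $\epsilon_{p,i}$. For a fixed pair $(c,s)$, the gain has second moment
\[K^{-4}\sum_i(c_{p,i}-s_{p,i})^2\le d(c,s)^2/K^2,\]
so its expected absolute value is at most $d(c,s)/K$. The absolute gains of all pairs of $M_{p-1}$ therefore sum to at most $k/20$ in expectation.

The remaining pairs of $M_t$ have expected total gain at least $0.33k$, and the length of a pair is at least its gain.
\end{proof}

Next we find a time at which many of these demands must be met by pairs of different lengths. Let $D(p)=8(\beta+1)KN_p$. Define $F_1(p)=p+1$, and let $F_{h+1}(p)$ be the result of applying $F_h$ to $p+1$ exactly $D(p)$ times.

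\begin{lemma}\label{lem:chain}
If $p\ge1$ and $F_h(p)\le R$, then there are rounds $p=p_1<\dots<p_h<F_h(p)$ such that
\[b(p_{i+1},p_h)\le\frac{k}{8KN_{p_i}}\qquad\text{for all }1\le i<h.\]
\end{lemma}
\begin{proof}
The case $h=1$ is trivial. To pass from $h$ to $h+1$, put $a_0=p+1$ and $a_{j+1}=F_h(a_j)$. The $D(p)$ intervals $[a_j,a_{j+1})$ with $0\le j<D(p)$ are disjoint and lie below $F_{h+1}(p)$. One of them has at most $(\beta+1)k/D(p)=k/(8KN_p)$ expected births. By induction it contains a sequence of $h$ rounds, starting at its left end, that satisfies the inequalities. Put $p$ in front of this sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h=8\rho+1$, $x_0=100(\rho+\beta)$ and $R=F_h(x_0)$. Take rounds $x_0=p_1<\dots<p_h$ from Lemma~\ref{lem:chain}, and let $t=p_h$.

By Lemma~\ref{lem:demand}, the pairs of $M_t$ of length at most $KN_{p_1}$ have expected total length at least $k/4$. Now let $i\ge2$. The pairs of $M_t$ that were born in round $p_i$ or later and have length at most $KN_{p_{i-1}}$ have expected total length at most
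\[KN_{p_{i-1}}\,b(p_i,t)\le k/8.\]
So, by Lemma~\ref{lem:demand} with $p=p_i$, the pairs with length in $(KN_{p_{i-1}},KN_{p_i}]$ have expected total length at least $k/8$. These $h$ ranges of lengths are disjoint. Hence $\mathbb{E}\,\cost(M_t)\ge hk/8>\rho k$, a contradiction.

It remains to bound $k$. For $p\ge x_0$ we have $p+1\le D(p)\le2^{2^p}$. We claim that $F_j(p)\le A_{2j}(p)$ for all $j\ge1$ and $p\ge x_0$. This is clear for $j=1$. By induction, with superscripts denoting iteration,
\[F_{j+1}(p)\le A_{2j}^{(D(p))}(D(p))=A_{2j+1}(D(p))\le A_{2j+1}^{(3)}(p)\le A_{2j+2}(p).\]
Thus $R\le A_{16\rho+2}(x_0)$. Since $20K^2\le R^2$ and $R\ge200$,
\[k=(20K^2)^{K^2R(R+1)}\le2^{2^R}\le A_{16\rho+3}(x_0).\]

Finally, suppose an algorithm has ratio and amortized recourse at most an integer $x$ on all instances with at most $k'$ servers. Then $k'<A_{16x+3}(200x)\le A_{200x}(200x)$, so $x\ge\alpha(k')/200$.
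\end{proof}

\section{Conclusion and Open Questions}

In general metrics, the competitive ratio and the amortized recourse can both be $O(\log^*k)$, but they cannot both be $o(\alpha(k))$. The main question is where the truth lies between these bounds. We expect the lower bound to be the right one. Our algorithm pays $O(\OPT)$ in cost and $O(1)$ recourse per arrival at each of its $h$ levels, and going below $\log^*k$ would require sharing both charges among levels.

The hard instance has unbounded dimension. It therefore leaves open the conjecture of~\cite{GKS20} that a constant ratio and constant recourse are compatible on the line. It would also be interesting to know how much recourse a ratio of $1+\varepsilon$ requires in general metrics, and whether our amortized bounds can be made to hold at every single arrival.

\end{document}
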